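\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Om}{\Omega}
\newcommand{\hOm}{\widehat\Omega}
\newcommand{\half}{[\tfrac12]}
\newcommand{\pt}{{\rm pt}}
\newcommand{\id}{{\rm id}}
\newcommand{\MSO}{{\rm MSO}}
\newcommand{\BU}{{\rm BU}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

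\title{Oriented orbifolds, dyadic weights and the virtual fundamental class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multivalued perturbations assign a rational homology class to the zero set of a section of an oriented orbibundle. Bai--Xu and Abouzaid--Bai, following Fukaya and Ono, removed the denominators when the isotropy representations are complex. We determine which denominators are needed when only an orientation is given: they are the powers of $2$. Every compact oriented derived orbifold has a virtual class in oriented bordism with $2$ inverted, and there is no virtual class over a ring in which $2$ is not a unit. At each odd prime we also construct a $p$-adic class that is compatible with products. It follows that the fundamental class of every closed oriented orbifold is represented by a smooth manifold, with neither branching nor weights.
\end{abstract}

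\maketitle

\section{Introduction}

Fukaya--Ono~\cite{FO1} and Cieliebak--Mundet i Riera--Salamon~\cite{CRS} define the Euler class of an oriented orbibundle by means of multivalued perturbations. McDuff~\cite{Mc} gave an intrinsic description of the perturbed zero sets as weighted branched manifolds, and proved that every compact oriented orbifold is resolved by such an object. The resulting classes are rational, and every prime occurs in their denominators: the teardrop with a cone point of order $k$ already has Euler number $1+1/k$. In this paper we decide how much of this branching and weighting is really needed.

A derived orbifold $X=(U,E,s)$ is a section $s$, with compact zero set, of a bundle $E$ over an orbifold $U$. We write $\Kk_*(Y)$ for the bordism groups of oriented derived orbifolds mapping to a finite complex $Y$ (Definition~\ref{def:der}), and $\Om_*(Y)$ for ordinary oriented bordism. Our main result is the following.

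\begin{thm}\label{thm:main}
There are homomorphisms
$$
\tau:\Kk_*(Y)\to\Om_*(Y)\half,
$$
natural in $Y$, such that $\tau(M)=[M]$ and $\tau(M\times X)=[M]\times\tau(X)$ for every closed oriented manifold $M$ over a finite complex. On the other hand, the class of a point is divisible by $2$ in $\Kk_0(\pt)$. Hence oriented derived orbifolds have a virtual fundamental class with coefficients in a commutative ring $\Lambda$ if and only if $2$ is invertible in $\Lambda$.
\end{thm}

Thus the virtual cycle can always be taken to be an unbranched manifold with a single weight $2^{-k}$. Rationally, $\tau$ differs from the class given by multisections by universal correction terms, which come from the fixed loci of groups of odd order (Proposition~\ref{prop:formula}). We do not know whether $\tau$ can be made compatible with products of arbitrary derived orbifolds. This can be done one prime at a time.

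\begin{thm}\label{thm:padic}
For each odd prime $p$ there are natural homomorphisms $\tau_p:\Kk_*(Y)\to\Om_*(Y)\otimes\Z_p$ such that $\tau_p(M)=[M]$ for manifolds $M$, and $\tau_p(X\times X')=\tau_p(X)\times\tau_p(X')$ for all $X,X'$.
\end{thm}

When there is no bundle $E$, the weight can be removed as well.

\begin{thm}\label{thm:res}
For every closed oriented effective orbifold $U$ there are a closed oriented smooth manifold $Z$ and a map $\phi:Z\to|U|$ to the orbit space such that $\phi_*[Z]=[U]$ in integral homology. If all isotropy groups have odd order, $\phi$ may be chosen to be a diffeomorphism over the complement of any given neighborhood of the singular set.
\end{thm}

In particular, orbifolds represent no more integral homology classes than manifolds do. The last statement of the theorem fails in general for isotropy of order $2$; see Example~\ref{ex:eight}.

Integral virtual classes were proposed by Fukaya and Ono~\cite{FO2}, developed by Parker~\cite{Par}, and constructed by Bai and Xu~\cite{BX}. Abouzaid and Bai~\cite{AB} lifted them to bordism. All of this work requires complex structures on the nontrivial isotropy representations. It uses perturbations that are complex polynomials in the normal directions, and the resulting counts do depend on the complex structures, even for the group $\Z/3$ (Example~\ref{ex:basic}(ii)). The moduli spaces of real or bordered curves of higher genus need not carry such structures. Theorem~\ref{thm:main} applies to any moduli space that has been presented as an oriented derived orbifold, and shows that complex structures are needed only at the prime $2$.

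Our proof has two steps, and neither involves a perturbation scheme. Orbifolds satisfy Poincar\'e duality in Morava $K$-theory~\cite{Ch}, and this has been used to define virtual classes in~\cite{ABl,AMS}. In the first step we take the class in $K(n)$-local oriented bordism and let the height $n$ tend to infinity. The limit is $\tau_p$. The classes $\tau_p$ at different primes have no reason to come from a common rational class, and the second step modifies them so that they do. We show that there are enough $p$-adic invariants, obtained by integrating characteristic classes over fixed loci, to change their values by an arbitrary small amount. We then use the density of $\Z$ in $\prod_p\Z_p$. All choices are made once, independently of $X$ and $Y$.

The definitions and two examples are in \S\ref{sec:der}. The $p$-adic classes are constructed in \S\ref{sec:padic}, and Theorem~\ref{thm:main} is proved in \S\ref{sec:dyadic}. In \S\ref{sec:res} we prove Theorem~\ref{thm:res}, compare $\tau$ with the rational Euler class, and say more about earlier work.

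\tableofcontents

\section{Derived orbifolds and bordism}\label{sec:der}

\subsection{Basic definitions}

All orbifolds are smooth and second countable, with bounded dimension and isotropy groups of bounded order. They need not be compact or effective. We write $|U|$ for the orbit space, $G_x$ for the isotropy group at $x$, and $BG$ for the orbifold $[\pt/G]$. A bundle is a real orbibundle unless we say otherwise. The letter $Y$ always denotes a finite CW complex, and $\Om_*=\Om_*(\pt)$.

We shall use a theorem of Pardon~\cite[Thm.~1.1, Cor.~1.3]{Pa1}: every such orbifold $U$ carries a bundle whose fiber at each $x$ is a nonzero multiple of the regular representation of $G_x$. We call such bundles {\bf regular}. Consequently $U=[P/H]$, where $P$ is a manifold and $H$ is a unitary group.

\begin{defn}\label{def:der}
An {\bf oriented derived orbifold} $X=(U,E,s)$ of dimension $d$ over $Y$ consists of an orbifold $U$, a bundle $E\to U$ with $\dim U-\operatorname{rank}E=d$, a smooth section $s$ whose zero set $Z_s\subset|U|$ is compact, an orientation of $\det TU\otimes\det E$, and a continuous map $f:|U|\to Y$.

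A {\bf restriction} of $X$ replaces $U$ by an open neighborhood of $Z_s$. The {\bf stabilization} of $X$ by a bundle $\pi:F\to U$ is
$$
X\oplus F:=\bigl(F,\ \pi^*(E\oplus F),\ \pi^*s\oplus\id\bigr).
$$
The abelian group $\Kk_d(Y)$ is generated by the isomorphism classes of such $X$, subject to the following relations. Disjoint union is the sum; restriction and stabilization do not change the class; and if $(U,E,s)$ is as above, but has dimension $d+1$ and $U$ has boundary, then its boundary represents zero.

A {\bf virtual fundamental class} with coefficients in $\Lambda$ is a natural homomorphism $\Kk_*(Y)\to H_*(Y;\Lambda)$ that takes each closed oriented manifold $f:M\to Y$ to $f_*[M]$.
\end{defn}

These are the oriented versions of the groups studied by Joyce~\cite{Jo} and Pardon~\cite{Pa2}. Reversing the orientation changes the sign of the class. The class is unchanged by homotopies of $f$, and by homotopies of $s$ whose zeros stay in a compact set.

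\subsection{Two examples}

\begin{example}\label{ex:basic}
(i) {\bf The prime $2$.} Let $\Z/2$ act on $\R$ by the sign. Take $U=[\R/(\Z/2)]$, $E=TU$ and $s_t(x)=x^3-tx$. For $t=-1$ the section is homotopic to $x$, so we have a stabilization of $B\Z/2$. For $t=1$ there are two zeros. One is the free orbit $\{\pm1\}$, which is a positive point. Near the other the section is homotopic to $-x$. Since $-1$ is an orientation reversing automorphism of $E$, this zero contributes $-[B\Z/2]$. Therefore
$$
[\pt]=2\,[B\Z/2]\quad\mbox{in }\Kk_0(\pt).
$$
So a virtual fundamental class over $\Lambda$ can exist only if $2$ is invertible in $\Lambda$.

\smallskip\noindent
(ii) {\bf Dependence on complex structures.} Let $L$ be the standard complex character of $\Z/3$ and $U=[L/(\Z/3)]$. The integer of~\cite{FO2,BX} counts the free zeros of a generic perturbation that is a complex polynomial near the origin. For $(U,L,z)$ it is $0$. For $(U,\overline L,\bar z)$ the perturbation has local degree $2$ at the origin and total degree $-1$, so the count is $-1$. But complex conjugation identifies the second of these oriented derived orbifolds with the negative of the first. Hence this count does not define a homomorphism on $\Kk_0(\pt)$.
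\end{example}

\section{The $p$-adic fundamental class}\label{sec:padic}

\subsection{Duality for orbifolds}

We consider a ring spectrum $R$ under $\MSO$, together with a localization functor $L$, of one of two kinds.

\smallskip\noindent
{\bf (A)} $p$ is an odd prime, $L$ is localization at the Morava $K$-theory $K(n)$ with $n\ge1$, and $R=R^{(n)}:=L\,\MSO$.

\smallskip\noindent
{\bf (B)} $R$ is $\MSO$ with coefficients in a subring $\Lambda\subset\Q$, and $L$ is the identity. In this case we allow only orbifolds whose isotropy groups have order invertible in $\Lambda$.

\smallskip
For $U=[P/H]$ let $hU=P\times_HEH$. Any two presentations are dominated by their fiber product, so $hU\to|U|$ is well defined up to canonical weak equivalence. For $A'\subset A\subset|U|$, denote the inverse images in $hU$ by $hA'\subset hA$, and put
$$
R^*(A,A'):=R^*(hA,hA'),\qquad R^\vee_*(A,A'):=\pi_*L\bigl(R\wedge hA/hA'\bigr),
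$$
where the quotient is a mapping cone. These groups have Mayer--Vietoris sequences, Thom isomorphisms for oriented bundles, and cup, cap and cross products. They also have slant products, because function spectra with target $R$ are $L$-local. For a finite complex $Y$ we have $\pi_*L(R\wedge Y_+)=R_*(Y)$.

For a finite group $G$, let $t_G\in R^0(BG\times BG)$ be the transfer of $1$ along the diagonal, which is a covering of degree $|G|$. Then
\begin{equation}\label{eq:BG}
R^\vee_*(BG)\to R^{-*}(BG),\quad z\mapsto t_G/z,\quad\mbox{is an isomorphism.}
\end{equation}
In case (B) this map is multiplication by $|G|$ on $\pi_*R$. In case (A), \eqref{eq:BG} is the $K(n)$-local self-duality of classifying spaces of finite groups. It is due to Greenlees--Sadofsky~\cite{GS} and Hovey--Sadofsky~\cite{HS}, and is given in this form by Strickland~\cite[\S8]{St}.

A proper representable map $g:U'\to U$ of oriented orbifolds has a {\bf Gysin class} $\gamma(g)\in R^*(|U|,|U|\setminus g(|U'|))$. To define it, write $g$ as an $H$-map $P'\to P$, lift this to an equivariant embedding in the product of $P$ with a representation, and apply the Pontryagin--Thom construction to the Borel constructions. As for manifolds, $\gamma$ commutes with transverse pullback and with products, and for a finite covering it is the transfer of $1$. If $g$ is followed by the zero section of an oriented bundle $\pi:F\to U$ with Thom class $u_F$, then $\gamma(g)$ is replaced by $\pi^*\gamma(g)\cup u_F$.

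Let $U$ be oriented, of dimension $m$ and without boundary. Let $\delta_U$ be the Gysin class of the diagonal $U\to U\times U$. For compact $K\subset|U|$ it restricts to a class on $K\times(|U|,|U|\setminus K)$, and so defines
$$
D_K:R^\vee_j(|U|,|U|\setminus K)\to R^{m-j}(K),\qquad z\mapsto\delta_U/z.
$$
These maps commute with restriction to smaller $K$. We choose signs so that, for a manifold, $D_K$ takes the usual fundamental class to $1$. The signs in the identities below depend only on dimensions, so they are the same as for manifolds, and we do not record them.

By~\cite[\S1.2]{MP}, $|U|$ has arbitrarily fine triangulations in which the isotropy is constant on open simplices. Take the barycentric subdivision of one. Then each closed simplex has a vertex $v$ such that its inverse image in a suitable chart $[\widetilde U/G_v]$ is an invariant cone with apex over $v$.

\begin{lemma}\label{le:dual}
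If $K$ is a finite subcomplex of such a triangulation, $D_K$ is an isomorphism.
\end{lemma}

\begin{proof}
The map $D_K$ comes from a map of spectra that is natural in $K$, so it is compatible with Mayer--Vietoris sequences. By induction on the number of simplices we may assume that $K$ is a closed simplex. Let $v$ be the vertex above, let $G=G_v$, and let $\widetilde K\ni\tilde v$ be the inverse images in the chart. Since $\widetilde K$ is contractible, $hK\simeq h\{v\}$. By Alexander duality, $(\widetilde U,\widetilde U\setminus\widetilde K)\to(\widetilde U,\widetilde U\setminus\tilde v)$ is an isomorphism on integral homology. The same is then true of the Borel constructions, so this map induces an isomorphism on $R^\vee_*$.

We may therefore assume that $K=\{v\}$, and, by excision, that $U=[V/G]$ for a representation $V$. The diagonal is transverse to $BG\times U\subset U\times U$. Its pullback is the diagonal of $BG$ followed by the zero section of $V$ in the second factor. Thus $\delta_U$ restricts to $t_G\cup u_V$, and $D_Kz=t_G/(u_V\cap z)$. This is an isomorphism by the Thom isomorphism and \eqref{eq:BG}.
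\end{proof}

Every compact set lies in a finite subcomplex. Hence there is exactly one family of classes
$$
[U]_K\in R^\vee_m(|U|,|U|\setminus K),\qquad K\subset|U|\mbox{ compact},
$$
that is compatible with restriction and satisfies $D_K[U]_K=1$. We call it the {\bf fundamental class}.

\begin{lemma}\label{le:fund}
{\rm(i)} The class $[U]_K$ does not change when $U$ is replaced by an open neighborhood of $K$. It is preserved by the natural maps between the rings $R$, and for a manifold it is the usual class.

\noindent{\rm(ii)} $[U\times U']_{K\times K'}=[U]_K\times[U']_{K'}$.

\noindent{\rm(iii)} If $\pi:F\to U$ is an oriented bundle and $K$ is regarded as a subset of its zero section, then $\pi_*(u_F\cap[F]_K)=[U]_K$.
\end{lemma}

\begin{proof}
In each case we check the defining equation. For (i) this is clear. For (ii) use $\delta_{U\times U'}=\delta_U\times\delta_{U'}$, and note that the sets $K\times K'$ are cofinal. For (iii), restrict $\delta_F$ to $U\times F$. The result is the Gysin class of the diagonal of $U$ followed by the zero section in the second factor, namely $(\id\times\pi)^*\delta_U\cup u_F$. Hence
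$$
1=\delta_F/[F]_K=\delta_U/\pi_*(u_F\cap[F]_K).\qedhere
$$
\end{proof}

\subsection{Virtual classes at finite height}

Let $X=(U,E,s)$ be an oriented derived orbifold of dimension $d$ over $Y$, and let $c\in\MSO^{2i}(hU)$. Suppose first that $U$ and $E$ are orientable. Orient them compatibly with $X$, and define
\begin{equation}\label{eq:vc}
\la X,c\ra_R:=f_*\bigl((c\cup s^*u_E)\cap[U]_{Z_s}\bigr)\in R_{d-2i}(Y).
\end{equation}
Reversing both orientations does not change this. By Lemma~\ref{le:fund}(iii), neither does stabilization by an orientable bundle, with $c$ pulled back. For general $X$ the orbifold and the bundle of $X\oplus E$ are orientable, and we put $\la X,c\ra_R:=\la X\oplus E,c\ra_R$.

\begin{prop}\label{prop:vc}
The class $\la X,c\ra_R$ is additive, natural in $Y$, and invariant under restriction and stabilization. It vanishes if $X$ is the boundary of a derived orbifold over which $c$ extends. It satisfies
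$$
\la X\times X',c\times c'\ra_R=\la X,c\ra_R\times\la X',c'\ra_R,
$$
and for a manifold $M$ it is $f_*(c\cap[M])$.
\end{prop}

\begin{proof}
The general definition replaces $X\oplus F$ by $(X\oplus E)\oplus(F\oplus F)$, and $F\oplus F$ is orientable. This gives invariance under all stabilizations. The remaining statements follow from Lemma~\ref{le:fund}, apart from the one about boundaries.

Formula \eqref{eq:vc} makes sense for continuous sections, and is invariant under homotopies whose zeros stay in a compact set. Suppose that $X$ bounds $(W,E,s)$, where $W$ and $E$ may be assumed oriented. Attach a collar $\partial W\times(-\infty,0]$ to $W$, and extend all the data by pullback. Let $t$ be the collar coordinate, extended by $0$ over $W$. Consider the sections $(s,t+\lambda)$ of $E\oplus\R$ for $-1\le\lambda\le1$. Their zeros lie in one compact set. For $\lambda=1$ we obtain, near the zero set, the stabilization of $X$ by a trivial line. For $\lambda=-1$ there are no zeros.
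\end{proof}

\subsection{Passing to infinite height}

Fix an odd prime $p$, and write $A=\Om_*\otimes\Z_{(p)}$ and $A_*(Y)=\Om_*(Y)\otimes\Z_{(p)}$. We need three standard facts.

\smallskip\noindent
$\bullet$ $A$ is a polynomial ring over $\Z_{(p)}$ with one generator in each positive degree divisible by $4$. The classes $v_n$, of degree $2p^n-2$, may be taken to be among the generators~\cite{Sto}.

\noindent
$\bullet$ $\pi_*R^{(n)}$ is the degreewise completion of $A[v_n^{-1}]$ at $I_n=(p,v_1,\dots,v_{n-1})$; see~\cite[\S2]{Ho} and~\cite[Prop.~7.10]{HSt}.

\noindent
$\bullet$ Both $A$ and $\pi_*R^{(n)}$ satisfy the hypothesis of Landweber's exact functor theorem~\cite{La}, and the complex bordism of $Y$ is finitely presented~\cite{CS}. Hence $A_*(Y)$ is a finitely presented $A$-module, and $R^{(n)}_*(Y)=\pi_*R^{(n)}\otimes_AA_*(Y)$.

\smallskip
For $k\ge1$ let $\bar A_k$ be the quotient of $A$ by $p^k$ and by all elements of degree greater than $k$. When $\deg v_n>k$, put
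$$
A_{n,k}:=\bar A_k[v,v^{-1}],\qquad\deg v=\deg v_n.
$$
Make this an $A$-algebra by sending $v_n$ to $v$, and every other generator to its class in $\bar A_k$. The image of $I_n$ is nilpotent, so $A\to A_{n,k}$ extends to $\pi_*R^{(n)}$. We obtain natural multiplicative maps
$$
q_{n,k}:R^{(n)}_*(Y)\to A_{n,k}\otimes_AA_*(Y),
$$
which are compatible as $k$ varies.

\begin{lemma}\label{le:stable}
Fix $Y$, $d$ and $k\ge d$. For all sufficiently large $n$, the map $x\mapsto1\otimes x$ is an isomorphism
$$
\iota_{n,k}:\Om_d(Y)/p^k\to\bigl(A_{n,k}\otimes_AA_*(Y)\bigr)_d.
$$
\end{lemma}

\begin{proof}
Choose a finite presentation of $A_*(Y)$, with generators in degrees between $0$ and $b$. For large $n$ the relations do not involve $v_n$. Then the presentation identifies $A_{n,k}\otimes_AA_*(Y)$ with $(\bar A_k\otimes_AA_*(Y))[v,v^{-1}]$. The module $\bar A_k\otimes_AA_*(Y)$ lies in degrees between $0$ and $k+b$. So if $\deg v>k+b+|d|$, only the coefficient of $v^0$ contributes in degree $d$. Since $k\ge d$, this coefficient group is $\Om_d(Y)/p^k$. Finally, an element of $A_d(Y)$ is a combination of the generators with coefficients that do not involve $v_n$, so $\iota_{n,k}$ is the identification just described.
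\end{proof}

Fix a nonprincipal ultrafilter $\omega$ on the positive integers. The group $\Om_{d-2i}(Y)/p^k$ is finite, so every sequence in it has a limit along $\omega$. Define
\begin{equation}\label{eq:taup}
\tau_p(X,c):=\Bigl(\lim_{n\to\omega}\ \iota_{n,k}^{-1}\,q_{n,k}\,\la X,c\ra_{R^{(n)}}\Bigr)_k\ \in\ \varprojlim_k\Om_{d-2i}(Y)/p^k=\Om_{d-2i}(Y)\otimes\Z_p.
\end{equation}

\begin{prop}\label{prop:taup}
The classes $\tau_p(X,c)$ have all the properties listed in Proposition~\ref{prop:vc}.
\end{prop}

\begin{proof}
Each property is an identity that involves finitely many complexes and degrees. Fix $k$ larger than these degrees. The maps $q_{n,k}$ and $\iota_{n,k}$ are natural and multiplicative, and $q_{n,k}$ takes the image of $x\in\Om_*(Y)$ to $1\otimes x$. By Lemma~\ref{le:stable} the identity therefore holds modulo $p^k$ for all large $n$. So it holds in the limit.
\end{proof}

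Taking $\tau_p(X):=\tau_p(X,1)$ proves Theorem~\ref{thm:padic}.

\section{The dyadic class}\label{sec:dyadic}

We first find generators for $\Kk_*(Y)\otimes\Q$, and then show that they can be detected $p$-adically. Let $\Ff_m(Y)\subset\Kk_*(Y)\otimes\Q$ be spanned by the derived orbifolds whose isotropy groups have order at most $m$. By transversality, $\Ff_1(Y)$ is spanned by manifolds.

\subsection{Surgery on the deepest stratum}

Fix $m\ge2$.

\begin{defn}\label{def:datum}
An {\bf $m$-datum} $D=(N,I,V,W)$ over $Y$ consists of a closed orbifold $N$ over $Y$ all of whose isotropy groups have order $m$, a bundle $I$ on which these groups act trivially, bundles $V,W$ whose fibers have no nonzero invariant vectors, and an orientation of $TN\oplus V\oplus W$. Bordisms of data are defined by allowing $N$ to have boundary. If $F\to N$ is a bundle with invariant part $F^0$ and complementary part $F'$, we put
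$$
D\oplus F:=(N,\,I\oplus F^0,\,V\oplus F',\,W\oplus F').
$$
For a group $G$ of order $m$, a {\bf $G$-datum} is an $m$-datum with $I=0$ and $N=N_0\times BG$, where $N_0$ is a manifold. Thus $V$ and $W$ are $G$-vector bundles over $N_0$.
\end{defn}

Suppose that the isotropy groups of $X=(U,E,s)$ have order at most $m$. The points where the order is $m$ form a closed suborbifold $S$, and $|S|$ is a manifold. The section $s|_S$ takes values in the invariant part $I$ of $E|_S$, which is an ordinary vector bundle over $|S|$. After a compactly supported perturbation it is transverse to the zero section of $I$. Let $N$ be its zero set, $V$ the normal bundle of $S$, and $W$ the complement of $I$ in $E|_S$. Restricting the bundles to $N$ gives an $m$-datum $D$, and we say that {\bf $X$ has datum $D$}. In this case $X\oplus F$ has datum $D\oplus F|_N$.

\begin{lemma}\label{le:surgery}
If $X$ has datum $D$, and $D$ is bordant to $D'$, then $X$ is bordant to a derived orbifold with datum $D'$. If two derived orbifolds have bordant data, their difference lies in $\Ff_{m-1}(Y)$.
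\end{lemma}

\begin{proof}
Use $s$ to identify a neighborhood of $N$ in $S$ with a neighborhood of the zero section in $I$. Extend this to a tubular neighborhood in $U$ modelled on $I\oplus V$, over which $E$ is the pullback of $I\oplus W$. The sections $s$ and $(i,v)\mapsto(i,0)$ agree along $S$. After a homotopy that is constant on $S$, they therefore agree on a closed disc bundle. We may also assume that $f$ factors through $|N|$ there.

Given a bordism from $D$ to $D'$, attach the disc bundle of its $I\oplus V$ to $U\times[0,1]$ along the disc bundle in $U\times\{1\}$, and round the corners. Extend $E$, $s$ and $f$ by the same formulas. The zero set is still compact, and the isotropy groups still have order at most $m$. A point of the attached piece has isotropy of order $m$ only if $v=0$, and such a point is a zero of $s$ only if $i=0$ as well. Hence the new boundary has datum $D'$.

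If $D'$ is empty, we may remove the stratum $S$ from the new boundary by restriction. Applying this to a difference proves the second statement.
\end{proof}

\begin{lemma}\label{le:split}
Let $D$ be an $m$-datum whose isotropy groups act faithfully on the fibers of $V$. Then a positive multiple of $D$ is bordant to a disjoint union of data $D_i\oplus I_i$, where each $D_i$ is a $G_i$-datum.
\end{lemma}

\begin{proof}
We may assume that $N$ is connected, with isotropy group $G$ and fibers $I_0,V_0,W_0$. Regard $G$ as a subgroup of ${\rm O}(I_0)\times{\rm O}(V_0)\times{\rm O}(W_0)$, with normalizer $\widetilde\Gamma$ and centralizer $C$. The orthonormal frames whose stabilizer is $G$ form a principal bundle $P\to|N|$ with group $\Gamma=\widetilde\Gamma/G$. Conversely such a bundle determines $N=[P/\widetilde\Gamma]$ and $I,V,W$. So the bordism group of data of this type is the oriented bordism of $Y\times B\Gamma$, twisted by the character $\det V_0\otimes\det W_0$. Here $B\Gamma$ is the classifying space.

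The homomorphism $C\to\Gamma$ has finite central kernel, and its image has finite index. Hence $Y\times BC\to Y\times B\Gamma$ is surjective on twisted rational homology, and therefore on twisted rational bordism. If $P$ is induced from a principal $C$-bundle $P'$, then $N=[P'/(C\times G)]=|N|\times BG$, as required.
\end{proof}

\begin{lemma}\label{le:model}
For each $G$-datum $D$ there are an integer $k>0$, a representation $Q$ of $G$, and a derived orbifold $y(D)$ with datum $k(D\oplus Q)$. Its ambient orbifold has the form $[P/G]$ and maps to $N_0\times BG$. The construction commutes with products by manifolds, and applies equally to bordisms of $G$-data.
\end{lemma}

\begin{proof}
Embed $V$ in $N_0\times V_1$, where $V_1$ is a representation with $V_1^G=0$. By Segal's theorem, the ring of stable $G$-maps $S^0\to S^0$ is the Burnside ring; see~\cite[Ch.~II]{tD}. It contains an element $e$ that restricts to zero on all proper subgroups and has positive degree on $G$-fixed sets. The unit sphere $S(V_1)$ is covered by finitely many invariant open sets, each of which retracts to an orbit with proper stabilizer. So some power of $e$ vanishes on $S(V_1)$. By the cofibration $S(V_1)_+\to S^0\to S^{V_1}$, this power extends over $S^{V_1}$.

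We obtain a representation $Q$ with $Q^G\ne0$ and a based $G$-map $h:S^{Q\oplus V_1}\to S^Q$ of degree $k>0$ on the fixed spheres. After an equivariant homotopy, $h$ is smooth on $O:=h^{-1}(Q)\subset Q\oplus V_1$, and its restriction to $O^G$ has exactly $k$ zeros, all nondegenerate and positive. The set $h^{-1}(0)$ is compact. Let $P$ be the inverse image of $O$ in $Q\times V$, and put
$$
y(D):=\bigl([P/G],\ Q\oplus W,\ h\oplus0\bigr).
$$
This has the stated properties.
\end{proof}

We call $y(D)$ a {\bf model} of $D$, and write $\mu(D)$ for the class of $y(D)/k$ in $\Ff_m(Y)/\Ff_{m-1}(Y)$.

\begin{prop}\label{prop:mu}
{\rm(i)} If $X$ has datum $\bigsqcup_i(D_i\oplus F_i)$, where $D_i$ is a $G_i$-datum and the $F_i$ are arbitrary bundles, then $X\equiv\sum_i\mu(D_i)$ modulo $\Ff_{m-1}(Y)$.

\noindent{\rm(ii)} The class $\mu(D)$ is independent of the model. It is unchanged by bordism, by adding the same $G$-vector bundle to $V$ and $W$, and by twisting the action by an automorphism of $G$.

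\noindent{\rm(iii)} The classes $\mu(D)$ span $\Ff_m(Y)/\Ff_{m-1}(Y)$.

\noindent{\rm(iv)} If $|G|$ is even, then $\mu(D)=0$.
\end{prop}

\begin{proof}
Choose models $y(D_i)$, with integers $k_i$ and representations $Q_i$, and let $k$ be a common multiple of the $k_i$. Let $F$ be a regular bundle on the ambient orbifold of $X$. After replacing $F$ by a large multiple, its restriction to the base of $D_i$ contains the trivial bundle with fiber $Q_i$. Write $F_i\oplus F=Q_i\oplus F_i'$ there. The bundle $F_i'$ pulls back to $y(D_i)$, and the derived orbifolds
$$
k\,(X\oplus F)\qquad\mbox{and}\qquad\bigsqcup_i\frac k{k_i}\,\bigl(y(D_i)\oplus F_i'\bigr)
$$
have the same datum. Lemma~\ref{le:surgery} now gives (i).

Invariance under bordism follows from Lemma~\ref{le:model}. The rest of (ii) follows by applying (i) to a model; note that twisting by an automorphism does not change the underlying $m$-datum. For (iii), stabilize $X$ by a regular bundle, so that Lemma~\ref{le:split} applies to its datum. Then use Lemma~\ref{le:surgery} and (i).

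If $|G|$ is even, the complement of the trivial summand in the real regular representation has odd dimension. Call it $\rho$. Add $\rho$ to both $V$ and $W$. Multiplication by $-1$ on the copy of $\rho$ in $V$ is an isomorphism from the new datum to its negative. Hence $\mu(D)=-\mu(D)$.
\end{proof}

Now let $G$ be nontrivial and of odd order. By Burnside's theorem, its nontrivial irreducible complex representations occur in pairs of distinct conjugates. Choose one from each pair, say $\rho_1,\dots,\rho_r$. For any $G$-datum we have
$$
V=\bigoplus_i\rho_i\otimes_\C\xi_i^+,\qquad W=\bigoplus_i\rho_i\otimes_\C\xi_i^-,
$$
where the $\xi_i^\pm$ are complex bundles over $N_0$. In particular $V$ and $W$ are complex, so $N_0$ is oriented. The virtual bundles $\xi_i=\xi_i^+-\xi_i^-$ give a map from $N_0$ to
$$
B_G:=(\Z\times\BU)^r,
$$
whose components are indexed by the ranks $\alpha\in\Z^r$. By Proposition~\ref{prop:mu}(ii), $\mu$ factors through the group
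$$
\Om_*(Y\times B_G)\otimes\Q=\Om_*(Y)\otimes H_*(B_G;\Q),
$$
and it is invariant under $\Aut(G)$. An automorphism acts by permuting and conjugating the factors of $B_G$, and by a sign on each component that records the change in complex orientation. So it acts through $H_*(B_G;\Q)$.

For each $G$, up to isomorphism, choose classes in $H_*(B_G;\Q)$ that map to a basis of the $\Aut(G)$-coinvariants. We take each class to be homogeneous and supported on one component, and rescale it so that it is represented by a $G$-datum over a point. List all these data, for all $G$, in one sequence $D_1,D_2,\dots$, with groups $G_1,G_2,\dots$. Put
$$
y_j:=y(D_j)\in\Kk_{d_j}(\pt).
$$
Induction on $m$, using Proposition~\ref{prop:mu}, gives the following.

\begin{cor}\label{cor:span}
The space $\Ff_m(Y)$ is spanned by the manifolds $M$ over $Y$ and the products $M\times y_j$ with $|G_j|\le m$.
\end{cor}

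\subsection{Fixed loci}\label{ss:fixed}

Put $\widehat\Z=\prod_{p\ {\rm odd}}\Z_p$ and $\hOm_*(Y)=\Om_*(Y)\otimes\widehat\Z$. Each group $\hOm_d(Y)$ is profinite. The ring $\hOm_*$ is torsion free and lies in degrees divisible by $4$. The classes \eqref{eq:taup} for all odd $p$ combine to give $\hat\tau(X,c)\in\hOm_*(Y)$. We write $\hat\tau(X)=\hat\tau(X,1)$, and call a natural homomorphism $\Kk_*(Y)\to\hOm_*(Y)$ {\bf linear} if it commutes with products by manifolds. For example, $\hat\tau$ is linear.

Let $G$ be nontrivial of odd order $m$. For an orbifold $U$, let $\widetilde U^G$ be the orbifold of pairs $(x,\varphi)$, where $\varphi:G\to G_x$ is an injective homomorphism. Over a chart $[\widetilde U/\Gamma]$ it is
$$
\Bigl[\Bigl(\bigsqcup_{\varphi:G\hookrightarrow\Gamma}\widetilde U^{\varphi(G)}\Bigr)\Big/\Gamma\Bigr].
$$
The map $\widetilde U^G\to U$ is proper, and $G$ acts on the fibers of every bundle pulled back from $U$. The isotropy group at $(x,\varphi)$ is the centralizer of $\varphi(G)$. It contains the center $Z(G)$ as a central subgroup that acts trivially on the chart. Dividing all morphism sets by $Z(G)$ gives an orbifold $U^G$ with the same orbit space. A bundle on $\widetilde U^G$ descends to $U^G$ when $Z(G)$ acts trivially on its fibers.

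Given $X=(U,E,s)$, the $G$-invariant part $E^G$ of the pullback of $E$ descends to $U^G$, and $s$ induces a section $s^G$ with compact zero set. The complements of the invariant parts of $TU$ and $E$ are complex, with multiplicity bundles
$$
\xi_i^+=\Hom_G(\rho_i,TU\otimes\C),\qquad\xi_i^-=\Hom_G(\rho_i,E\otimes\C).
$$
So the orientation of $X$ induces an orientation of $(U^G,E^G,s^G)$. Let $X^G_\alpha$ be the part of it where the ranks of the $\xi_i^+-\xi_i^-$ are $\alpha\in\Z^r$.

The bundles $\xi_i^\pm$ need not descend, since $Z(G)$ acts on them by $m$th roots of unity. However, the Adams operation $\psi^m$ is an integral combination of Schur functors of degree $m$, and these do descend. So do the identities that express the additivity of $\psi^m$. We thus obtain classes
$$
\kappa_i=\psi^m(\xi_i^+)-\psi^m(\xi_i^-)
$$
in the $K$-theory of $U^G$, which pull back to the corresponding classes under stabilization. For a monomial $c$ in the Conner--Floyd Chern classes of $r$ virtual bundles, define
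$$
\theta_{G,\alpha,c}(X):=\hat\tau\bigl(X^G_\alpha,\,c(\kappa_1,\dots,\kappa_r)\bigr).
$$
If $D$ is a $G$-datum over a point, let $\la c,D\ra_\alpha\in\Om_*$ be the bordism class obtained by capping $c(\psi^m\xi_1,\dots,\psi^m\xi_r)$ with the part of $N_0$ on which the ranks are $\alpha$.

\begin{lemma}\label{le:theta}
Each $\theta_{G,\alpha,c}$ is a linear natural homomorphism $\Kk_*(Y)\to\hOm_*(Y)$, of some even degree. It vanishes on $X$ if no isotropy group of $X$ contains a copy of $G$. If $D$ is a $G$-datum over a point, then
\begin{equation}\label{eq:theta}
\theta_{G,\alpha,c}(y(D))=k\sum_{\varphi\in\Out(G)}\la c,\varphi^*D\ra_\alpha.
\end{equation}
\end{lemma}

\begin{proof}
The operation $X\mapsto X^G_\alpha$ commutes with restriction, with boundaries and with products by manifolds. It takes $X\oplus F$ to $X^G_\alpha\oplus F^G$. The first statement therefore follows from Proposition~\ref{prop:taup}, and the second is clear.

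If $U=[P/G]$, every $\varphi$ is an automorphism of $G$. The group $G$ acts on the set of these by conjugation, with stabilizer $Z(G)$. So $U^G$ is the manifold $\Out(G)\times P^G$. For a model, the component indexed by $\varphi$ is, near its zero set, a stabilization of $k$ copies of $N_0$. Its orientation and virtual multiplicity bundles are those of $\varphi^*D$. Since $\hat\tau$ is the usual class on manifolds, \eqref{eq:theta} follows.
\end{proof}

The ordinary Chern classes of $\psi^m\xi$ are polynomial generators of $H^*(\BU;\Q)$, because $\psi^m$ multiplies the $j$th component of the Chern character by $m^j$. Moreover, if $D\in H_t(B_G;\Q)$, then $\la c,D\ra_\alpha$ vanishes for $\deg c>t$ and is the ordinary pairing for $\deg c=t$. This triangularity has the following consequence.
\begin{equation}\label{eq:basis}
\parbox{0.85\textwidth}{\it The functionals $\la c,\cdot\,\ra_\alpha$ with $\deg c\le t$ form a basis of the $(\Om_*\otimes\Q)$-dual of $\Om_*\otimes H_{\le t}(B_{G,\alpha};\Q)$, where $B_{G,\alpha}$ is the component indexed by $\alpha$.}
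\end{equation}

\begin{lemma}\label{le:delta}
For each $j$ there is a linear natural homomorphism $\delta_j:\Kk_*(Y)\to\hOm_{*-d_j}(Y)$ that vanishes on manifolds and on $y_1,\dots,y_{j-1}$, and takes $y_j$ to a nonzero integer $n_j$.
\end{lemma}

\begin{proof}
Fix $i\le j$ and put $G=G_i$. The classes $D_l$ with $l\le j$ and $G_l=G$ are independent in the coinvariants. So their sums over $\Out(G)$ are independent in $H_*(B_G;\Q)$. These sums involve finitely many components and degrees. By \eqref{eq:theta} and \eqref{eq:basis}, after clearing denominators we find an $\Om_*$-linear combination $\theta_i$ of the $\theta_{G,\alpha,c}$, of degree $-d_i$, that takes $y_i$ to a nonzero integer and kills the other $y_l$ with $l\le j$ and $G_l=G$. By Lemma~\ref{le:theta} it also kills manifolds, and every $y_l$ with $G_l\ne G$ and $|G_l|\le|G|$.

If we order the indices by $|G_i|$, the matrix $(\theta_i(y_l))_{i,l\le j}$ over the commutative ring $\hOm_*$ is therefore triangular, with nonzero integers on the diagonal. Its determinant is a nonzero integer $n_j$. The $j$th row of the adjugate matrix gives the required $\hOm_*$-linear combination of the $\theta_i$.
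\end{proof}

\subsection{Construction of the class}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We define linear natural homomorphisms $\tau^{(j)}:\Kk_*(Y)\to\hOm_*(Y)$ of degree zero, starting with $\tau^{(0)}=\hat\tau$. Suppose that $\tau^{(j-1)}$ is given. Since $\Z$ is dense in $\widehat\Z$, there is $a_j\in\hOm_{d_j}$ such that
$$
\tau^{(j-1)}(y_j)-j!\,n_j\,a_j
$$
lies in the image of $\Om_{d_j}$. Put $\tau^{(j)}=\tau^{(j-1)}-j!\,a_j\,\delta_j$. Then $\tau^{(j)}(y_j)$ lies in this image, and by Lemma~\ref{le:delta} it is not changed at any later step.

Because of the factors $j!$, the sequence $\tau^{(j)}(X)$ converges in the profinite group $\hOm_d(Y)$ for every $X$. The limit $\tau$ is a linear natural homomorphism, and $\tau(M)=[M]$ for manifolds. By linearity, $\tau(M\times y_j)$ also lies in the image of $\Om_*(Y)$.

It remains to see that all values of $\tau$ lie in $\Om_*(Y)\half$. The group $\widehat\Z/\Z\half$ is torsion free and divisible. Hence $\Om_*(Y)\half$ injects into $\hOm_*(Y)$, and the quotient
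$$
\Om_*(Y)\otimes\bigl(\widehat\Z/\Z\half\bigr)
$$
is a rational vector space. The map from $\Kk_*(Y)$ to this quotient induced by $\tau$ therefore factors through $\Kk_*(Y)\otimes\Q$. It vanishes on the spanning set of Corollary~\ref{cor:span}, so it is zero.

This constructs $\tau$. Composing with $\Om_*(Y)\half\to H_*(Y;\Z\half)$ gives a virtual fundamental class over any ring in which $2$ is invertible. The converse is Example~\ref{ex:basic}(i).
\end{proof}

\begin{rmk}\label{rmk:cons}
(i) By Example~\ref{ex:basic}(i), $\Kk_*(Y)$ is a $\Z\half$-module. So the theorem says that $\Om_*(Y)\half$ is a natural direct summand of $\Kk_*(Y)$. In particular, two closed oriented manifolds are bordant through oriented derived orbifolds exactly when their difference is $2$-primary torsion.

\smallskip\noindent
(ii) For a finite group $G$, the map $M\mapsto G\times M$ from $\Om_*$ to the bordism of orientation preserving $G$-actions has the left inverse $P\mapsto\tau([P/G])$ once $2$ is inverted. Abouzaid and Bai split the complex analog integrally, and point out that the oriented one has no integral splitting~\cite[\S1.1]{AB}.
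\end{rmk}

\section{Resolutions and the Euler class}\label{sec:res}

\subsection{Resolutions without branching}

Let $U$ be a closed oriented effective orbifold of dimension $d$. Let $P$ be a compact submanifold with boundary, of codimension zero, in its smooth part. The closure $C\subset|U|$ of the complement of $P$ is a finite complex. Consider the class
$$
\beta=[\partial P\to C]\in\Om_{d-1}(C).
$$

\begin{prop}\label{prop:beta}
The order of $\beta$ is a power of $2$. If all isotropy groups have odd order, then $\beta=0$.
\end{prop}

\begin{proof}
Let $R$ be as in (A) or (B), and consider $\la U,1\ra_R\in R_d(|U|)$. By Lemma~\ref{le:fund}(i), its image in $R_d(|U|,C)\cong R_d(P,\partial P)$ is the fundamental class of $P$. By exactness, $\beta$ maps to zero in $R_{d-1}(C)$.

Taking $R=R^{(n)}$ with $n$ large and using Lemma~\ref{le:stable}, we find that $\beta$ is divisible by $p^k$ for every odd prime $p$ and every $k$. Since $\Om_{d-1}(C)$ is finitely generated, the order of $\beta$ is a power of $2$. If the isotropy groups have odd order, we may also use (B) with $\Lambda=\Z_{(2)}$, and so $\beta=0$.
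\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Choose $P$ to meet every component of $U$, and let $2^k\beta=0$. Glue $2^k$ copies of $P$ to a manifold over $C$ that bounds their boundary. The result is a closed oriented manifold that maps to $|U|$ with degree $2^k$ on each component. So $2^k[U]$ is represented by a manifold. An odd multiple of any integral homology class is represented by a manifold~\cite[\S15]{CF}, and the representable classes form a subgroup. Hence $[U]$ is representable.

If the isotropy groups have odd order we may take $k=0$. Choose $P$ so that its interior contains the complement of the given neighborhood. The map just constructed is then a diffeomorphism over this complement.
\end{proof}

\begin{example}\label{ex:eight}
Let $\lambda$ be the tautological line bundle over $\R P^4$, let $a=w_1(\lambda)$, and put $\xi=\lambda\oplus\R^3$. The sphere bundle of $\xi\oplus\R$ is an orientable $8$-manifold, and multiplication by $-1$ on $\xi$ preserves its orientation. Let $U$ be the quotient. Its singular set consists of two copies of $\R P^4$. Take $C$ to be a tubular neighborhood of this set.

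A map that is a diffeomorphism over $P$, and takes the rest of a closed manifold into $C$, would show that the projective bundle $\mathbb P(\xi)\to\R P^4$ is null bordant over $\R P^4$. Let $t$ be the first Stiefel--Whitney class of the tautological line on $\mathbb P(\xi)$. The vertical tangent bundle has total class $(1+t+a)(1+t)^3$, so its second class is $ta$. The characteristic number $(ta)^3a=t^3a^4$ of the map is nonzero. So the second statement of Theorem~\ref{thm:res} fails for $U$.
\end{example}

\subsection{Comparison with multisections}

Write $\la X,c\ra_\Q$ for the class \eqref{eq:vc} in case (B) with $\Lambda=\Q$. When $U$ is effective, Lemma~\ref{le:fund}(i) shows that $[U]$ maps to the usual rational fundamental class. So the image of $\la X,1\ra_\Q$ in $H_d(Y;\Q)$ is the Poincar\'e dual of the Euler class of $E$, localized by $s$. This is the class that multisections define; see~\cite{CRS} and~\cite[\S4.3]{Mc}.

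\begin{prop}\label{prop:formula}
For each nontrivial group $G$ of odd order and each $\alpha$ there is a power series $c_{G,\alpha}$ in Conner--Floyd classes, with coefficients in $\Om_*\otimes\Q$, such that
$$
\tau(X)=\la X,1\ra_\Q+\sum_{G,\alpha}\bigl\la X^G_\alpha,\,c_{G,\alpha}(\kappa_1,\dots,\kappa_r)\bigr\ra_\Q\quad\mbox{in }\Om_*(Y)\otimes\Q
$$
for all $X$. In particular, the two classes agree rationally when all isotropy groups are $2$-groups.
\end{prop}

\begin{proof}
For a given $X$ only finitely many $X^G_\alpha$ have nonempty zero set, and only finitely many terms of each series contribute. Lemma~\ref{le:theta} holds with $\la\cdot,\cdot\ra_\Q$ in place of $\hat\tau$, by the same proof.

Suppose that the series have been chosen for $|G|<m$, so that the difference $T$ of the two sides vanishes on $\Ff_{m-1}(Y)$ for all $Y$. This is true for $m=2$. If $G$ has odd order $m$, then $T\circ\mu$ is an $\Aut(G)$-invariant, $\Om_*$-linear functional on $\Om_*(B_G)\otimes\Q$. By \eqref{eq:basis}, on the component $\alpha$ it equals $|\Out(G)|\,\la c_{G,\alpha},\cdot\,\ra_\alpha$ for some power series $c_{G,\alpha}$. By \eqref{eq:theta}, the formula with these new terms holds for all $y_j$ with $|G_j|\le m$. Both sides are linear, so it holds on $\Ff_m(Y)$ by Corollary~\ref{cor:span}.
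\end{proof}

Thus Theorem~\ref{thm:main} can be read as an integrality statement. All odd denominators in a rational virtual count are cancelled by universal characteristic numbers of the fixed loci of odd order groups.

We finish by comparing the argument with earlier work. Lemma~\ref{le:dual} is a form of Cheng's duality theorem~\cite{Ch}, and \eqref{eq:vc} follows the construction of Abouzaid--McLean--Smith~\cite{AMS}. We have normalized the class by the diagonal, as Strickland~\cite{St} does for finite groupoids, because this makes it canonical. Large heights are used to obtain information about ordinary homology in~\cite{ABl,AMS}, and Lemma~\ref{le:stable} is an algebraic relative of Hovey's theorem that the $p$-completion of ${\rm BP}$ splits off the product of its $K(n)$-localizations~\cite{Ho}. In discussing Hamiltonian loops, Abouzaid and Bai~\cite[\S1.2]{AB} remark that chromatic methods give results after $p$-completion, but that they do not know how to make these compatible. For virtual classes, \S\ref{sec:dyadic} provides a way to do so.

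Surgery on the deepest stratum goes back to Conner and Floyd~\cite{CF}. Druschel~\cite{Dr} used it to compute the rational bordism of oriented orbifolds, and Joyce~\cite{Jo} used orbifold strata to show that Kuranishi bordism is infinitely generated. Schmaltz~\cite{Sc} solves a different Steenrod problem from the one in Theorem~\ref{thm:res}: he represents rational homology classes of an orbifold by suborbifolds.

\begin{thebibliography}{AMS}

\bibitem[AB]{AB} M. Abouzaid and S. Bai, Bordism and resolution of singularities, arXiv:2412.04451.

\bibitem[ABl]{ABl} M. Abouzaid and A. Blumberg, Arnold conjecture and Morava $K$-theory, arXiv:2103.01507.

\bibitem[AMS]{AMS} M. Abouzaid, M. McLean and I. Smith, Complex cobordism, Hamiltonian loops and global Kuranishi charts, arXiv:2110.14320.

\bibitem[BX]{BX} S. Bai and G. Xu, An integral Euler cycle in normally complex orbifolds and $\Z$-valued Gromov--Witten type invariants, arXiv:2201.02688.

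\bibitem[Ch]{Ch} M. C. Cheng, Poincar\'e duality in Morava $K$-theory for classifying spaces of orbifolds, preprint (2013).

\bibitem[CRS]{CRS} K. Cieliebak, I. Mundet i Riera and D. Salamon, Equivariant moduli problems, branched manifolds, and the Euler class, {\it Topology} {\bf 42} (2003), 641--700.

\bibitem[CF]{CF} P. Conner and E. Floyd, {\it Differentiable Periodic Maps}, Springer (1964).

\bibitem[CS]{CS} P. Conner and L. Smith, On the complex bordism of finite complexes, {\it Publ. Math. IH\'ES} {\bf 37} (1969), 117--221.

\bibitem[tD]{tD} T. tom Dieck, {\it Transformation Groups}, de Gruyter (1987).

\bibitem[Dr]{Dr} K. Druschel, Oriented orbifold cobordism, {\it Pacific J. Math.} {\bf 164} (1994), 299--319.

\bibitem[FO1]{FO1} K. Fukaya and K. Ono, Arnold conjecture and Gromov--Witten invariant, {\it Topology} {\bf 38} (1999), 933--1048.

\bibitem[FO2]{FO2} K. Fukaya and K. Ono, Floer homology and Gromov--Witten invariant over integer of general symplectic manifolds: summary, {\it Adv. Stud. Pure Math.} {\bf 31} (2001), 75--91.

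\bibitem[GS]{GS} J. Greenlees and H. Sadofsky, The Tate spectrum of $v_n$-periodic complex oriented theories, {\it Math. Z.} {\bf 222} (1996), 391--405.

\bibitem[Ho]{Ho} M. Hovey, Bousfield localization functors and Hopkins' chromatic splitting conjecture, {\it Contemp. Math.} {\bf 181} (1995), 225--250.

\bibitem[HS]{HS} M. Hovey and H. Sadofsky, Tate cohomology lowers chromatic Bousfield classes, {\it Proc. Amer. Math. Soc.} {\bf 124} (1996), 3579--3585.

\bibitem[HSt]{HSt} M. Hovey and N. Strickland, Morava $K$-theories and localisation, {\it Mem. Amer. Math. Soc.} {\bf 139} (1999), no. 666.

\bibitem[Jo]{Jo} D. Joyce, Kuranishi homology and Kuranishi cohomology, arXiv:0707.3572.

\bibitem[La]{La} P. Landweber, Homological properties of comodules over $MU_*(MU)$ and $BP_*(BP)$, {\it Amer. J. Math.} {\bf 98} (1976), 591--610.

\bibitem[Mc]{Mc} D. McDuff, Groupoids, branched manifolds and multisections, {\it J. Symplectic Geom.} {\bf 4} (2006), 259--315.

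\bibitem[MP]{MP} I. Moerdijk and D. Pronk, Simplicial cohomology of orbifolds, {\it Indag. Math.} {\bf 10} (1999), 269--293.

\bibitem[Pa1]{Pa1} J. Pardon, Enough vector bundles on orbispaces, {\it Compos. Math.} {\bf 158} (2022), arXiv:1906.05816.

\bibitem[Pa2]{Pa2} J. Pardon, Orbifold bordism and duality for finite orbispectra, {\it Geom. Topol.} {\bf 27} (2023), arXiv:2006.12702.

\bibitem[Par]{Par} B. Parker, Integral counts of pseudo-holomorphic curves, arXiv:1309.0585.

\bibitem[Sc]{Sc} W. Schmaltz, The Steenrod problem for orbifolds and polyfold invariants as intersection numbers, arXiv:1904.02186.

\bibitem[Sto]{Sto} R. Stong, {\it Notes on Cobordism Theory}, Princeton University Press (1968).

\bibitem[St]{St} N. Strickland, $K(n)$-local duality for finite groups and groupoids, {\it Topology} {\bf 39} (2000), 733--772.

\end{thebibliography}

\end{document}
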